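\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Zero-cycles on classifying spaces and complex cobordism}
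\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and let $r$ be a positive integer. We construct a finite
solvable group $G$ with $H^i(BG,\Z/p)=0$ for $0<i\le r$ such that the smooth
projective models of $BG$ carry a zero-cycle of order $p$ over the function
field of a complex surface. For odd $p$, these models have a decomposition of
the diagonal in complex cobordism, but none in motivic cobordism. The cycle is
detected by a $p$-adic reciprocity law for differential forms.
\end{abstract}

\maketitle

\section{Introduction}\label{section:Intro}
Let $G$ be a linear algebraic group over $\C$. Totaro \cite{Totaro1} defined
the Chow ring of the classifying space $BG$ and proposed that it should be
governed by complex cobordism. Krishna \cite[\S~12]{Krishna} confirmed this for
connected reductive groups away from the torsion primes. He showed that the
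realization map from the motivic to the complex cobordism of $BG$ is an
isomorphism once the torsion index is inverted. In this paper, we show that at
the primes dividing the order of a finite group, the zero-cycles on the
quotients $V/G$ escape topology in a strong sense.

Let $G$ be finite, let $V$ be a faithful representation and let $X$ be a smooth
projective model of $V/G$. The groups $A_0(X_E)$ of zero-cycles of degree zero
over the extensions $E$ of $\C$ obstruct a positive answer to Noether's
problem. They also obstruct the Chow K\"unneth and mixed Tate properties of $BG$
\cite{Totaro2}. They are non-zero for some $E$ in the examples of Saltman
\cite{Saltman}, Bogomolov \cite{Bogomolov}, Peyre \cite{Peyre} and
Hoshi-Kang-Yamasaki \cite{HKY}. In each of these, the reason is topological. One
finds a class in $H^i(G,\Q/\Z)$, with $i=2$ or $3$, which is unramified and
non-zero in $H^i(\C(X),\Q/\Z)$. A class of degree $i$ can only detect cycles over
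fields of transcendence degree at least $i$. One might therefore hope that the
zero-cycles over fields of bounded transcendence degree are controlled by the
cohomology of $G$ in a bounded range.

Our main result, Theorem~\ref{thm:Main}, shows that no such range exists, even
in transcendence degree two. {\sl For every prime $p$ and every $r$, there is a
finite solvable group $G$ such that $H^i(BG,\Z/p)=0$ for $0<i\le r$, while
$A_0(X_E)$ has an element of order $p$ for the function field $E$ of a complex
surface.} This element pairs trivially with every unramified cohomology class of
$X$ with $\Q/\Z$-coefficients. For odd $p$, we also prove a topological
vanishing in all degrees. {\sl The class $[\Delta_X]-[X\times x]$ vanishes in
$MU^*(U\times X)$ for some dense open subset $U$ of $X$.} The same class is
non-zero in motivic cobordism for every $U$.

The cycle is detected as follows. A $p$-group of class two determines a closed
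subscheme $Z$ of a Grassmannian over $\F_p$, which parametrizes the planes on
which the commutator vanishes. Over a $p$-adically valued field, the logarithmic
derivatives of the Kummer generators of a torsor span a plane. If their exterior
product is large enough, this plane reduces to a point of $Z$. We show that the
residue theorem holds separately for each isolated point of $Z$, up to a small
error. An isolated point whose plane contains no non-zero $\F_p$-rational vector
then gives an invariant of zero-cycles. A group of automorphisms can permute
such points freely, while having no invariants in the cohomology of low degree.
This gives the examples.

The use of differential forms in characteristic $p$ against rationality is due
to Koll\'ar \cite{Kollar}, and against decompositions of the diagonal to Totaro
\cite{Totaro3}. Such forms have been applied to Noether's problem by Ambrosi and
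Valloni \cite{AV} and, for infinitesimal group schemes, in \cite{UDF}. The
relation between symbols and forms which we use comes from Bloch and Kato
\cite{BK}, and was applied to complex varieties by Bloch and Esnault \cite{BE}.
Our weight argument for the vanishing of cohomology follows Quillen
\cite{Quillen}. For varieties other than linear quotients, zero-cycles which are
invisible to the Brauer group were found by Parimala and Suresh \cite{PS}. Ottem
\cite{Ottem} recently showed that a cohomological decomposition of the diagonal
need not come from a Chow-theoretic one. To our knowledge, neither conclusion of
Theorem~\ref{thm:Main} was known for classifying spaces.

We do not settle the conjecture of \cite{Totaro1} that
$\CH^*(BG)\to MU^*(BG)\otimes_{MU^*}\Z$ is an isomorphism at $p$ whenever
$MU^*(BG)_{(p)}$ is concentrated in even degrees. In particular, we do not claim
that our groups satisfy its hypothesis. The other limits of the result are
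recorded in Remark~\ref{remk:Limits}.

\section{Basic constructions}\label{section:Basic}
We fix a prime $p$ and an isomorphism of fields between $\C$ and
$k=\ov{\Q}_p$. We use the following notations.
\begin{enumerate}
\item $v$ is the valuation of $k$ with $v(p)=1$, and $\sO_k$ is its valuation
ring.
\item $n=p^\nu$, where $\nu(p-1)>2$. One can take $\nu=3$ for every $p$, and
$\nu=1$ for $p\ge5$. We identify $\mu_n$ with $\Z/n$.
\item $\pi\in k$ is an element such that
\begin{equation}\label{eqn:pi}
2v(\pi)<\nu \quad{\rm and}\quad 3v(\pi)>\nu+\frac1{p-1}.
\end{equation}
Such an element exists by the choice of $\nu$.
\end{enumerate}

\subsection{Models of classifying spaces}\label{subsection:Models}
Let $G$ be a finite group. A {\sl model} of $BG$ is a smooth projective variety
$X$ birational to $V/G$ for some faithful representation $V$. Any two models are
stably birational by the no-name lemma. Hence the group $A_0(X_E)$ depends only
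on $G$ and on the extension $E$ of $\C$. It is killed by $|G|$, since $X$ is
dominated by a rational variety with this degree. Recall from \cite{Bogomolov}
that
\begin{equation}\label{eqn:Br}
H^3(X,\Z)_{\rm tors}\cong\Br(X)\subseteq H^3(G,\Z).
\end{equation}

Let $h$ be an oriented cohomology theory. We say that a smooth projective
variety $X$ has a {\sl decomposition of the diagonal in $h$} if
$[\Delta_X]-[X\times x]$ vanishes in $h(U\times X)$ for a point $x\in X(\C)$ and
a dense open subset $U\subseteq X$. A decomposition in $\CH^*\otimes\Z_{(p)}$
forces $A_0(X_E)\otimes\Z_{(p)}=0$ for all $E$
({\sl cf.} \cite[Theorem~2.1]{Totaro2} and its proof).

\subsection{Groups of class two}\label{subsection:Groups}
Let $N$ be a lattice with a basis $\{e_i\}$ and with dual lattice $M$. Set
$A=N/n$. Let $K\subseteq\wedge^2A$ be a direct summand and set
$C=(\wedge^2A)/K$. Let $R\subseteq\wedge^2M$ be the lattice of forms whose
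reduction modulo $n$ vanishes on $K$.

Let $\Gamma$ be a finite group of order prime to $p$ which acts on $A$ and
preserves $K$. Choose a bilinear map $\beta:A\times A\to C$ such that
$\beta(a,a')-\beta(a',a)=a\wedge a'$. By averaging, we can assume that $\beta$
is $\Gamma$-equivariant. We let $P$ be the set $A\times C$ with the group law
\[
(a,c)(a',c')=(a+a',\,c+c'+\beta(a,a')),
\]
and we set $G=P\rtimes\Gamma$.

For a field $E\supseteq\C$, Kummer theory gives $H^1(E,A)=(N\otimes E^*)/n$.
Given $a=(a_i)\in N\otimes E^*$ and $\rho\in\wedge^2M$, we write
\[
\rho(a)=\sum_{i<j}\rho(e_i,e_j)\{a_i,a_j\}\in K_2(E).
\]

\begin{lem}\label{lem:Lift}
The $A$-torsor defined by $a$ lifts to a $P$-torsor if and only if
$\rho(a)\in nK_2(E)$ for all $\rho\in R$.
\end{lem}
\begin{proof}
The obstruction in $H^2(E,C)$ is the cup product of $a$ with itself along
$\beta$. Since $-1$ is an $n$-th power, we have $(a_i)\cup(a_i)=0$. The
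obstruction is therefore $\sum_{i<j}(e_i\wedge e_j)\otimes(a_i)\cup(a_j)$.
As $C$ is free over $\Z/n$ and $R$ maps onto its dual, the lemma follows from
the isomorphism $K_2(E)/n\cong H^2(E,\Z/n)$ of \cite{MS}.
\end{proof}

Let $\Gr$ be the Grassmannian of planes in $N$, with its Pl\"ucker embedding.
Let $Z\subseteq\Gr_{\F_p}$ be the common zero scheme of the forms in $R$.
Thus $Z(\ov\F_p)$ consists of the planes $B\subseteq N\otimes\ov\F_p$ such that
$\wedge^2B\subseteq K\otimes\ov\F_p$.

\begin{defn}\label{defn:Special}
A plane $B\in Z(\ov\F_p)$ is called {\sl special} if the following hold.
\begin{enumerate}
\item $B$ is an isolated point of $Z_{\ov\F_p}$.
\item $B$ contains no non-zero vector of $N/p$.
\item A basis of $B$ lifts to vectors $b_1,b_2\in N\otimes\sO_k$ such that
$\rho(b_1,b_2)\in n\sO_k$ for all $\rho\in R$.
\item The stabilizer $\Gamma_B$ acts trivially on $\wedge^2B$.
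\end{enumerate}
\end{defn}

\section{A reciprocity law for zero-cycles}\label{section:Rec}
In this section we attach an invariant of zero-cycles to a plane which satisfies
the first two conditions of Definition~\ref{defn:Special}.

\subsection{The valued field}\label{subsection:Field}
Let $F$ be the henselization of $k(s_1,s_2)$ for the Gauss valuation. Let $\sO$
be its valuation ring and $\fm$ the maximal ideal. For a finite extension $k_0$
of $\Q_p$ with uniformizer $\varpi$, let $\sO_0$ be the henselization of
$\sO_{k_0}[s_1,s_2]_{(\varpi)}$ and let $F_0$ be its fraction field. Then
$\sO_0$ is an excellent discrete valuation ring with uniformizer $\varpi$, and
$F$ is the union of the fields $F_0$.

The derivations $\partial_j=\partial/\partial s_j$ extend uniquely to every
finite extension of $F$. They preserve each $\sO_0$, which is ind-\'etale over
$\sO_{k_0}[s_1,s_2]$. Since every element of $F^*$ is a constant times a unit,
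we have
\begin{equation}\label{eqn:dlog}
\partial_j\log f\in\sO\quad{\rm for\ all}\ f\in F^*.
\end{equation}

Let $Y$ be a smooth projective curve over $F_0$. Every element of
$\Omega^3_{F_0(Y)/k_0}$ is uniquely of the form $ds_1\wedge ds_2\wedge\theta$
with $\theta\in\Omega^1_{F_0(Y)/F_0}$. For $g_1,g_2,g_3\in F_0(Y)^*$, we define
the relative $1$-form $\langle g_1,g_2,g_3\rangle$ by
\[
d\log g_1\wedge d\log g_2\wedge d\log g_3
=ds_1\wedge ds_2\wedge\langle g_1,g_2,g_3\rangle.
\]
This defines a homomorphism on Milnor's group $K^M_3(F_0(Y))$, and its values
have at most simple poles on $Y$.

\begin{lem}\label{lem:Vertical}
Let $\sY$ be a regular projective model of $Y$ over $\sO_0$ with relative
dualizing sheaf $\omega$. Then the rational section
$\varpi\langle g_1,g_2,g_3\rangle$ of $\omega$ has no pole along any component
of the special fiber.
\end{lem}
\begin{proof}
Let $\sO'$ be the local ring of such a component and let $\tau$ be a uniformizer
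of $\sO'$. Since $\sO'$ is regular, it is the quotient of a localization of
$\sO_0[X_0,\dots,X_m]$ by a regular sequence $(f_1,\dots,f_m)$. The Poincar\'e
residue $\omega_0=dX_0\cdots dX_m/df_1\cdots df_m$ generates the stalk of
$\omega$. For $u_1,u_2,u_3\in\sO'$ with lifts $\wt u_i$, one has
\[
du_1\wedge du_2\wedge du_3=
\pm\frac{\partial(f_1,\dots,f_m,\wt u_1,\wt u_2,\wt u_3)}
{\partial(s_1,s_2,X_0,\dots,X_m)}\ ds_1\wedge ds_2\wedge\omega_0.
\]
The Jacobian lies in $\sO'$ because the $\partial_j$ preserve $\sO_0$. Each
$d\log g_i$ is the sum of an integer multiple of $d\tau/\tau$ and the
logarithmic differential of a unit. Hence
$\tau\langle g_1,g_2,g_3\rangle\in\sO'\omega_0$. Since $\tau$ divides $\varpi$,
the lemma follows.
\end{proof}

\subsection{The invariant}\label{subsection:Inv}
Let $U$ be a smooth variety over $k$ with a smooth projective compactification
$\ov U$. Let $a\in N\otimes\sO(U)^*$ be such that the associated $A$-torsor on
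$U$ lifts to a $P$-torsor. For a closed point $x$ of $U_F$, we set
\[
\eta(x)=\partial_1\log a(x)\wedge\partial_2\log a(x)
\ \in\ \wedge^2N\otimes F(x).
\]
If $\eta(x)\ne0$, it defines a point of $\Gr(F(x))$. As $F$ is henselian, this
point has a well defined reduction. We say that $x$ {\sl has type} $B$ if
$\eta(x)\neq0$ and this reduction is $B$. We define a homomorphism
\begin{equation}\label{eqn:phi}
\phi_B:Z_0(U_F)\to\wedge^2N\otimes(F/\pi^2\fm)
\end{equation}
by $\phi_B(x)=\Tr_{F(x)/F}\,\eta(x)$ if $x$ has type $B$, and $\phi_B(x)=0$
otherwise.

\begin{prop}\label{prop:Rec}
Suppose that $B$ satisfies (1) and (2) of Definition~\ref{defn:Special}. Then
$\phi_B$ vanishes on every cycle which is rationally equivalent to zero on
$\ov U_F$.
\end{prop}
\begin{proof}
We use the moving lemma for smooth projective varieties
({\sl cf.} \cite[Part~I, Chapter~II, \S~3.5]{Levine}). It says that a rational
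equivalence between cycles on $U_F$ can be given by curves in
$\ov U_F\times{\mathbb P}^1$ whose fibers over $0$ and $\infty$ lie in $U_F$.
It therefore suffices to treat the image of ${\rm div}(f)$, where $Y$ is a
connected smooth projective curve over $F$ with a map to $\ov U_F$, and $f$ is a
non-constant function on $Y$ whose zeros and poles map into $U_F$.

We pull $a$ back to $F(Y)$. By Lemma~\ref{lem:Lift}, we have
\begin{equation}\label{eqn:Rec0}
\rho(a)\in nK_2(F(Y))\quad{\rm for\ all}\ \rho\in R.
\end{equation}
We choose $k_0$ so large that $Y$, the functions $a_i$ and $f$, each of their
zeros and poles, and the relations~\eqref{eqn:Rec0} are defined over $F_0$. We
also arrange that $B$ is defined over the residue field of $k_0$ and that
$v(\varpi)<\nu-2v(\pi)$. We now work over $F_0$ and consider the form
\[
\Theta=\sum_{i<j}(e_i\wedge e_j)\otimes\langle a_i,a_j,f\rangle.
\]

{\sl Step 1: The residues of $\Theta$.}
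Let $r_y\in\wedge^2N\otimes F_0(y)$ be the residue of $\Theta$ at a closed point
$y$. If $y$ is a zero or a pole of $f$, then each $a_i$ is a unit at $y$ and
\begin{equation}\label{eqn:Rec1}
r_y={\rm ord}_y(f)\,\eta(y).
\end{equation}
If $f$ is a unit at $y$, then
\begin{equation}\label{eqn:Rec2}
r_y={\rm ord}_y(a)\wedge w_y
\end{equation}
for some $w_y\in N\otimes F_0(y)$, where ${\rm ord}_y(a)\in N$. If $\Theta=0$,
the assertion follows from~\eqref{eqn:Rec1}. So we assume that $\Theta\ne0$.

The pairing $(\alpha,\alpha')\mapsto\alpha\wedge\alpha'\wedge d\log f$ on the
three-dimensional space $\Omega^1_{F_0(Y)/k_0}$ has rank at most two. Hence the
coefficients of $\Theta$ satisfy the Pl\"ucker relations and define a morphism
$\gamma:Y\to\Gr$. At a pole $y$ of $\Theta$, the point $\gamma(y)$ is the plane
of $r_y$. Let $\Sigma$ be the set of poles $y$ such that $\gamma(y)$ reduces
to $B$.

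If $f$ is a unit at a pole $y$, then $\gamma(y)$ contains a primitive vector of
$N$ by~\eqref{eqn:Rec2}. Its reduction then contains a non-zero vector of $N/p$,
and so $y\notin\Sigma$ by condition~(2). It follows from~\eqref{eqn:Rec1} that
the value of $\phi_B$ on the image of ${\rm div}(f)$ is the class of
\[
\xi=\sum_{y\in\Sigma}\Tr_{F_0(y)/F_0}(r_y).
\]

{\sl Step 2: The support of $\Theta$ modulo $n$.}
By \cite{Lipman}, there is a regular projective model $\sY$ of $Y$ over $\sO_0$
to which $\gamma$ extends. Let $D\subset\sY$ be the closure of the polar divisor
of $\Theta$. By Lemma~\ref{lem:Vertical}, $\varpi\Theta$ is a global section of
$\wedge^2N\otimes\omega(D)$. For $\rho\in R$, the relation~\eqref{eqn:Rec0}
expresses $\rho(\Theta)/n$ as a sum of forms $\langle g,g',f\rangle$. The same
lemma then shows that
\begin{equation}\label{eqn:Rec3}
\rho(\varpi\Theta)\in nH^0(\sY,\omega(D)).
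\end{equation}

Let $z$ be a point of the special fiber. Near $z$, we can write
$\varpi\Theta=\wt\gamma\otimes\theta$, where $\wt\gamma$ is a unimodular
Pl\"ucker vector for $\gamma$ and $\theta$ is a section of $\omega(D)$. If
$\gamma(z)\notin Z$, then $\rho(\wt\gamma)$ is a unit at $z$ for some
$\rho\in R$. In that case, $\theta$ is divisible by $n$ by~\eqref{eqn:Rec3}. We
conclude that the reduction of $\varpi\Theta$ modulo $n$ is supported on
$\gamma^{-1}(Z)$.

By condition~(1), the sets $\gamma^{-1}(B)$ and $\gamma^{-1}(Z\setminus\{B\})$
are closed and disjoint. Hence there is a global section $\Theta_B$ of
$\wedge^2N\otimes\omega(D)/n$ which agrees with $\varpi\Theta$ near
$\gamma^{-1}(B)$ and vanishes outside $\gamma^{-1}(B)$.

{\sl Step 3: The residue theorem.}
Consider the composite of the boundary map and the trace map
\[
{\rm res}:H^0(\sY,\omega(D)/\omega)\to H^1(\sY,\omega)\to\sO_0.
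\]
Up to a sign, it is the sum of the traces of the residues, as one sees on the
generic fiber. Since $D$ is finite and flat over $\sO_0$, the sequence
$0\to\omega\to\omega(D)\to\omega(D)/\omega\to0$ remains exact modulo $n$. We also
have $H^1(\sY,\omega/n)=H^1(\sY,\omega)/n$. It follows that ${\rm res}$ modulo
$n$ kills every global section of $\omega(D)/n$.

As $\sO_0$ is henselian, $D$ is a disjoint union of local schemes. The section
$\Theta_B$ agrees with $\varpi\Theta$ on those whose closed point lies in
$\gamma^{-1}(B)$, and it vanishes on the others. The generic points of the former
are precisely the points of $\Sigma$. We obtain
\[
\varpi\xi\equiv\pm{\rm res}(\Theta_B)=0\pmod n.
\]
Since $\nu-v(\varpi)>2v(\pi)$, this shows that
$\xi\in\wedge^2N\otimes\pi^2\fm$ and completes the proof.
\end{proof}

\section{Non-trivial zero-cycles}\label{section:Nontrivial}
We now construct a torsor on which $\phi_B$ does not vanish. The following is a
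special case of the calculation in \cite[\S~4]{BK}.

\begin{lem}\label{lem:Symbol}
For $\lambda\in\sO_k$, let $\psi(\lambda)$ be the class of
$\{1+\pi^2\lambda s_1s_2,\,s_1\}$ in $K_2(F)/n$. Then $\psi$ is additive, it
vanishes on $n\sO_k$, and
\[
\{1-\pi\lambda s_1,\,1-\pi\mu s_2\}=-\psi(\lambda\mu)
\quad{\rm in}\ K_2(F)/n\quad{\rm for\ all}\ \lambda,\mu\in\sO_k.
\]
\end{lem}
\begin{proof}
Since $F$ is henselian, \eqref{eqn:pi} implies that $1+\pi^3\sO$ consists of
$n$-th powers. As $\pi$ divides $n$, the first two assertions follow.

For non-zero $x,y\in\fm$, set $c=1+xy/(1-x)$, so that $1-x(1-y)=(1-x)c$. The
Steinberg relations for $x$ and $x(1-y)$ give
\begin{equation}\label{eqn:Symbol0}
\{1-x,1-y\}=-\{c,\,x(1-y)\}.
\end{equation}
In particular, the left side is divisible by $n$ if $xy\in\pi^3\sO$. We can
assume $\lambda\mu\ne0$, and we take $x=\pi\lambda s_1$ and $y=\pi\mu s_2$. By the
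last observation, $\{c,1-y\}$ is divisible by $n$. Moreover, $c$ and $1+xy$
differ by an $n$-th power, and so do $x$ and $s_1$. The formula now follows
from~\eqref{eqn:Symbol0}.
\end{proof}

\begin{thm}\label{thm:Criterion}
Let $G=P\rtimes\Gamma$ be as in \S~\ref{subsection:Groups} and let $X$ be a model
of $BG$. If there is a special plane, then $A_0(X_E)$ contains an element of
order $p$ for some finite extension $E$ of $\C(s_1,s_2)$.
\end{thm}
\begin{proof}
Let $B$ be special and let $b_j=\sum_ib_{ji}e_i$ be as in
Definition~\ref{defn:Special}(3). Define $a'\in N\otimes F^*$ by
\[
a'_i=(1-\pi b_{1i}s_1)(1-\pi b_{2i}s_2).
\]
We have $K_2(k(s_j))/n=0$ by Tsen's theorem. Hence Lemma~\ref{lem:Symbol} gives
$\rho(a')=-\psi(\rho(b_1,b_2))=0$ in $K_2(F)/n$ for all $\rho\in R$. By
Lemma~\ref{lem:Lift}, $a'$ comes from a $P$-torsor over $F$.

Let $V$ be a faithful representation of $G$. Choose a dense $G$-invariant open
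subset $V^\circ$ with free action such that the $A$-torsor $V^\circ/C$ over
$U=V^\circ/P$ is given by some $a\in N\otimes\sO(U)^*$. By Hilbert's Theorem~90,
every $P$-torsor over $F$ is the fiber of $V^\circ\to U$ at an $F$-point. So there
is $x\in U(F)$ such that $a(x)=a'$ in $H^1(F,A)$. For $g\in\Gamma$, we then have
$a(gx)=ga'$ in $H^1(F,A)$.

By~\eqref{eqn:dlog}, the vector $\partial_j\log a(gx)$ modulo $n\sO$ depends only
on this class. It follows that
\[
\partial_j\log a(gx)\equiv-\pi\,gb_j\pmod{\pi\fm},\qquad
\eta(gx)\equiv\pi^2\,gb_1\wedge gb_2\pmod{\pi^2\fm}.
\]
Thus $gx$ has type $B$ if and only if $g\in\Gamma_B$. Fix $x_0\in U(k)$ and note
that $\eta(gx_0)=0$. Using condition~(4), we get
\begin{equation}\label{eqn:Criterion0}
\phi_B\Big(\sum_{g\in\Gamma}\,([gx]-[gx_0])\Big)
=|\Gamma_B|\,\pi^2\,b_1\wedge b_2.
\end{equation}
This is an element of order $p$ in $\wedge^2N\otimes(F/\pi^2\fm)$.

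We can assume that $X$ is a compactification of $U/\Gamma$ and that the quotient
map extends to a morphism $\mu:\ov U\to X$. The cycle in~\eqref{eqn:Criterion0}
is $\mu^*(z)$, where $z=[\mu(x)]-[\mu(x_0)]$. By Proposition~\ref{prop:Rec}, the
order of $z$ in $A_0(X_F)$ is divisible by $p$. The point $x$ is defined over a
finite extension $E\subset F$ of $k(s_1,s_2)$. The order of $z$ in $A_0(X_E)$ is
then finite and divisible by $p$.
\end{proof}

The criterion already applies to rather small groups with trivial Bogomolov
multiplier.

\begin{cor}\label{cor:Small}
For $p\ge5$, there is a group of order $p^{15}$ whose models $X$ satisfy
$\Br(X)=0$, while $A_0(X_E)\ne0$ for the function field $E$ of a surface.
\end{cor}
\begin{proof}
Take $n=p$ and $\Gamma=1$. Let $A$ have the basis $e_1,f_1,e_2,f_2,u_1,u_2$ and
let $\epsilon\in\F_p$ be a non-square. Let $K$ be spanned by the six bivectors
\[
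\begin{array}{lll}
e_1\wedge(e_2+u_1), & f_2\wedge(u_1-\epsilon f_1), & -(e_1+f_2)\wedge u_1,\\
e_1\wedge(f_2+u_2), & e_2\wedge(u_2-f_1), & -(e_1+e_2)\wedge u_2.
\end{array}
\]
Then $|P|=p^{15}$. Since $K$ is spanned by decomposable elements, $\Br(X)=0$ by
\cite[Lemma~5.1]{Bogomolov}. Let $\kappa_1$ and $\kappa_2$ be the sums of the two
rows. The bivector
\[
\kappa_1+\sqrt\epsilon\,\kappa_2
=(e_1+\sqrt\epsilon f_1)\wedge(e_2+\sqrt\epsilon f_2)
\]
defines a plane $B$ which satisfies (2), (3) and (4) of
Definition~\ref{defn:Special}.

To check (1), write an element of $K\otimes\ov\F_p$ as
$\xi=\xi_0+x_1\wedge u_1+x_2\wedge u_2$, where $\xi_0$ does not involve the
$u_i$, while $x_1\in\langle e_1,f_2\rangle$ and $x_2\in\langle e_1,e_2\rangle$. If
$\xi$ is decomposable, then $\xi_0\wedge x_i=0$. Both of these planes meet $B$
trivially, so this forces $x_1=x_2=0$ on a neighborhood of $B$ in $Z$. Then $\xi$
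lies in the pencil $\langle\kappa_1,\kappa_2\rangle$, which meets $\Gr$ in only
two points.
\end{proof}

\section{Groups with no cohomology in a range}\label{section:Acyclic}
Fix $r\ge2$. Set $m=2r+1$, $q=p^m$ and $H=(\F_q^*)^m$. Let
$\delta:H\to\F_q^*$ be the product of the coordinates. Let $I$ be the set of
characters $\chi:H\to\F_q^*$ which factor through one of the $m$ projections.
It contains the trivial character.

Let $\sW=W_\nu(\F_q)$ be the ring of truncated Witt vectors. It is a Galois
extension of $\Z/n$ of degree $m$. Let $J=\sW^I$, where $h\in H$ acts on the
coordinate $\chi$ by the Teichm\"uller lift of $\delta(h)\chi(h)$. We regard $J$
as a free $\Z/n$-module and set $A=J\oplus J$. We let $\Gamma=H$ if $p=2$. For
odd $p$, we let $\Gamma=H\times\{\pm1\}$, where $-1$ acts as a scalar.

The module $J\otimes_{\Z/n}\sW$ has a natural basis $\{\epsilon_{\sigma,\chi}\}$,
indexed by the automorphisms $\sigma$ of $\sW$ and by $\chi\in I$. This basis is
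permuted by the Galois group, and $H$ acts on $\epsilon_{\sigma,\chi}$ by the
lift of $\sigma\circ(\delta\chi)$. Consider the symmetric tensors
\begin{equation}\label{eqn:K}
\sum_\sigma\ \sum_{\chi,\chi'\in I}c_\sigma(\chi\chi')\
\epsilon_{\sigma,\chi}\otimes\epsilon_{\sigma,\chi'},
\end{equation}
where the $c_\sigma$ are arbitrary $\sW$-valued functions on the characters of
$H$. They form a direct summand of $J\otimes J\otimes\sW$ which is stable under
$\Gamma$ and under the Galois group. It descends to a $\Gamma$-stable direct
summand
\[
K\subseteq J\otimes J\subseteq\wedge^2A.
\]
{\sl For the rest of this text, $G=P\rtimes\Gamma$ is the solvable group defined
by these data.}

\begin{lem}\label{lem:Special}
Let $u=\sum_{\chi\in I}\epsilon_{{\rm id},\chi}$. The reductions of $b_1=(u,0)$
and $b_2=(0,u)$ span a special plane $B$.
\end{lem}
\begin{proof}
The bivector $b_1\wedge b_2=u\otimes u$ is of the form~\eqref{eqn:K}, which
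gives~(3). A non-zero vector of $A/p$ has non-zero components for every $\sigma$.
Since $m>1$, this gives~(2). An element of $H$ which preserves the line of $u$ is
killed by all $\chi\in I$ and hence is trivial. As $-1$ acts trivially on
$\wedge^2A$, we get~(4).

For (1), we show that $Z(\ov\F_p)$ is finite. A non-zero tensor~\eqref{eqn:K}
over $\ov\F_p$ is a decomposable bivector if and only if it has rank one. Being
symmetric, it is then $w\otimes w$, where
$w=\sum_\chi w_\chi\epsilon_{\sigma,\chi}$ for a single $\sigma$. If $\chi$ and
$\chi'$ factor through the same projection, we have
\[
w_\chi w_{\chi'}=w_1w_{\chi\chi'}.
\]
Taking $\chi=\chi'$, we see that $w_1\ne0$. The same relation now shows that every
$w_\chi/w_1$ is a $(q-1)$-th root of unity. This leaves finitely many
possibilities for the line of $w$.
\end{proof}

\begin{lem}\label{lem:Acyclic}
One has $H^i(G,\Z/p)=0$ for $0<i\le r$.
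\end{lem}
\begin{proof}
It suffices to show that $H^i(P,\ov\F_p)^H=0$. The cohomology rings of $A$ and $C$
are generated by copies of their duals in degrees one and two, and $C$ is a
quotient of $\wedge^2A$. The Hochschild-Serre spectral sequence therefore shows
that every character of $H$ in $H^i(P,\ov\F_p)$ is the inverse of a product
\[
\prod_{l=1}^j(\delta\chi_l)^{p^{a_l}},\qquad
1\le j\le2i<m,\quad\chi_l\in I,\quad 0\le a_l<m.
\]
Since $j<m$, there is a factor $\F_q^*$ of $H$ on which all $\chi_l$ are trivial.
On this factor, the product is $t\mapsto t^e$, where $e=\sum_lp^{a_l}$. We carry
digits in base $p$, using $p^m\equiv1$ modulo $q-1$. This shows that $e$ is
congruent to an integer in $[1,q-1]$ with at most $j$ non-zero digits. As $q-1$
has $m$ non-zero digits, $e\not\equiv0$. The character is thus non-trivial.
\end{proof}

We shall also need the following property of $K$. Choose
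$\rho_1,\dots,\rho_l\in R$ which give a basis of $\Hom(C,\Z/n)$. Let
$\Lambda\subset\wedge^*M\otimes\Q$ be the graded $\Z_{(p)}$-algebra generated by
$M$ and the elements $\rho_e/n$.

\begin{lem}\label{lem:Lambda}
If $p$ is odd, then
$\Lambda^j=n^{-\lfloor j/2\rfloor}\wedge^jM\otimes\Z_{(p)}$ for all $j\ne2$.
\end{lem}
\begin{proof}
Let $\ov R\subseteq\wedge^2(M/p)$ be the span of the $\rho_e$. By Nakayama's
lemma and induction on $j$, it suffices to show that
$\ov R\wedge(M/p)=\wedge^3(M/p)$ and $\ov R\wedge\ov R=\wedge^4(M/p)$.

Let $x_a$ and $y_a$ be corresponding coordinates on the two copies of $J/p$.
Since $K$ consists of symmetric tensors in $J\otimes J$, the space $\ov R$
contains $x_ax_b$, $y_ay_b$ and $x_ay_b-x_by_a$. This accounts for all monomials
of degree three, and for those of degree four which have even degree in $x$.
Modulo $\ov R\wedge\ov R$, the monomial $x_ax_bx_cy_d$ is symmetric in $(c,d)$ and
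antisymmetric in $(b,c)$. It is therefore equal to its negative and vanishes. The
same holds with $x$ and $y$ interchanged.
\end{proof}

\section{The complex cobordism of the generic point}\label{section:MU}
We assume in this section that $p$ is odd. Up to the last step in the proof of
Proposition~\ref{prop:MU}, we write $MU$ for the $p$-localization of complex
cobordism.

\subsection{Small maps}\label{subsection:Small}
Let $U$ be a smooth complex variety and let $X$ be a connected pointed space. A
continuous map $f:U\to X$ has a class $[f]\in[\Sigma^\infty U_+,MU\wedge X]$.
Note that $\wt{MU}_2(X)=H_2(X,\Z_{(p)})$. We call $f$ {\sl small} if, after
replacing $U$ by a dense Zariski open subset, we can write
$[f]=\sum_i\alpha_i\lambda_i$ with $\alpha_i\in MU^2(U)$ and with torsion classes
$\lambda_i\in\wt{MU}_2(X)$. Smallness is clearly preserved by composing with
continuous maps out of $X$.

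If $X$ is smooth and projective of dimension $d$, Poincar\'e duality identifies
$[\Sigma^\infty U_+,MU\wedge X_+]$ with $MU^{2d}(U\times X)$, and it takes the class
of a map to the class of its graph. Thus $X$ has a decomposition of the diagonal
if and only if $[{\rm id}_X]$ vanishes on a dense open subset.

\begin{lem}\label{lem:Formal}
Let $f:U\to X$ be as above.
\begin{enumerate}
\item If $U'\to U$ is finite \'etale of degree prime to $p$ and $U'\to X$ is
small, then $f$ is small.
\item Let $g:X\dashrightarrow X'$ be a rational map of smooth projective
varieties which is defined on $f(U)$. If $f$ is small, then so is $g\circ f$.
\item For smooth projective $X$, the smallness of ${\rm id}_X$ is a stable
birational invariant.
\end{enumerate}
\end{lem}
\begin{proof}
The transfer of the pull-back of $[f]$ is ${\rm tr}(1)\cdot[f]$. The class
${\rm tr}(1)\in MU^0(U)$ is the degree plus a nilpotent element and hence is a
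unit. This proves~(1).

For (2), resolve the graph of $g$ without changing it over the domain of $g$. The
class of this resolution in $MU^*(X\times X')$ defines a map of $MU$-modules
$MU\wedge X_+\to MU\wedge X'_+$, which agrees with $g_*$ over that domain. It
preserves the class of a point, sends $[f]$ to $[g\circ f]$, and sends torsion
classes to torsion classes.

The birational invariance in (3) follows from (2). The invariance under product
with ${\mathbb P}^1$ follows in one direction by contracting ${\mathbb A}^1$, and
in the other by restricting to a general slice and projecting.
\end{proof}

\subsection{Enlarging the center}\label{subsection:Center}
The forms $\rho_e$ identify $C$ with $\mu_n^l\subset S=\G_m^l$. We set
\[
Q=P\rtimes\{\pm1\},\qquad\wh P=(P\times S)/C,\qquad\wh Q=(Q\times S)/C.
\]
Let $h_1,\dots,h_l$ be the first Chern classes of the coordinates of
$\wh Q\to S/C\cong\G_m^l$. Let $T=(N\otimes{\mathbb R})/nN$, so that
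$A\subset T$. Let $\sT\to B\wh P$ be the principal $T$-bundle associated to
$\wh P\to A\subset T$. Then $\sT$ is a classifying space for $N\times_A\wh P$, and
there is a $T$-equivariant map $\sT\to T/A=BN$.

This map is a principal $BS$-fibration. Its class in $H^3(N,\Z)^l$ is torsion and
hence is zero. Therefore
\[
\sT\simeq BN\times BS,\qquad H^*(\sT,\Z)=\wedge^*M\otimes\Z[t_1,\dots,t_l].
\]
The central extension $P\times S\to\wh P$ is the pull-back of $P\to A$. Up to a
sign, it is also the pull-back of the Kummer extension $S\to S/C$. Hence
$h_e\equiv\pm\rho_e$ modulo $n$ on $\sT$. After changing each $t_e$ by an element
of $\wedge^2M$, we have $h_e=nt_e\pm\rho_e$. In particular,
\begin{equation}\label{eqn:Quot}
H^*(\sT,\Q)/(h_1,\dots,h_l)=\wedge^*M\otimes\Q,
\end{equation}
and the image of $H^*(\sT,\Z_{(p)})$ in this ring is $\Lambda$. Set
$L=\Hom(\Lambda,\Z_{(p)})$. By~\eqref{eqn:Quot}, we can view $L$ both inside
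$H_*(\sT,\Q)$ and inside $\wedge^*N\otimes\Q$. Lemma~\ref{lem:Lambda} gives
\begin{equation}\label{eqn:L}
L_j=n^{\lfloor j/2\rfloor}\wedge^jN\otimes\Z_{(p)}\quad{\rm for}\ j\ne2.
\end{equation}

The module $MU_*(\sT)$ is free. We regard it as a submodule of its
rationalization $MU_*\otimes H_*(\sT,\Q)$.

\begin{lem}\label{lem:L}
The module $MU_*\otimes L$ is a direct summand of $MU_*(\sT)$. The image of $L_j$
in $MU_j(B\wh Q)$ is torsion for $j=2$, and is zero for $j\ne0,2$.
\end{lem}
\begin{proof}
We have $MU^*(\sT)=MU^*[[\wt t_1,\dots,\wt t_l]]\otimes\wedge^*M$, where
$\wt t_e$ is the cobordism Chern class lifting $t_e$ and the exterior generators
are pulled back from circles. Consider the map to $MU^*\otimes\wedge^*M\otimes\Q$
given by rationalization and~\eqref{eqn:Quot}. It is the identity on $\wedge^*M$,
and it sends $\wt t_e$ to $\exp(\mp\rho_e/n)$. Here
$\exp(t)=t+\sum_{i\ge2}c_it^i/i!$ is the exponential of the universal formal group
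law. One has $c_i\in MU^*$, since $\exp'(t)$ is an integral power series in
$\exp(t)$.

As $\rho_e^i/i!\in\wedge^{2i}M$, Lemma~\ref{lem:Lambda} shows that our map takes
values in $MU^*\otimes\Lambda$. It is onto, by descending induction on the
exterior degree. It is therefore a split surjection, and it kills the monomials
of large degree in the $\wt t_e$. The first assertion follows on taking duals.

The element $-1\in\wh Q$ induces a self-map of $\sT$ which commutes with the map to
$B\wh Q$ up to homotopy. It fixes the classes $h_e$ and acts on $L_j$ by $(-1)^j$.
Since $p$ is odd, $L_j$ maps to zero for odd $j$.

An element $w\in\pi_1(T)=nN$ defines a class in $\wt{MU}_1(T)$, which acts on
$MU_*(\sT)$. The image of this operator dies in $B\wh P$, because
$\sT\to B\wh P$ is $T$-invariant. The operator preserves $L\otimes\Q$, as the
classes $h_e$ come from $B\wh P$. Projecting to $T/A$, we see that it acts on
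$L\otimes\Q$ by the exterior product with $w$. By~\eqref{eqn:L}, we have
$L_{2i}=nN\wedge L_{2i-1}$ for $i\ge2$, while $nN\wedge L_1$ has finite index in
$L_2$. This proves the second assertion.
\end{proof}

\begin{lem}\label{lem:Generic}
The classifying map $U\to B\wh Q$ of an algebraic $\wh Q$-torsor on a smooth
complex variety is small.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:Formal}(1), we can pass to a double cover and assume that the
torsor comes from $\wh P$. We shrink $U$ so that the line bundles associated to
the characters of $A$ and of $S/C$ are trivial. The classifying map then lifts to
$f:U\to\sT$, and $f^*(h_e)=0$ for all $e$. The unreduced class of $f$ lies in
$MU^*(U)\otimes_{MU_*}MU_*(\sT)$, and rationally it lies in $MU^*(U)\otimes L$. By
Lemma~\ref{lem:L}, its component in a complementary summand is given by finitely
many torsion classes of $MU^*(U)$.

By \cite[Th\'eor\`eme~3.1]{CTV}, the colimit of $H^*(U',\Z)$ over the dense open
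subsets $U'\subseteq U$ is torsion-free. The colimit of the Atiyah-Hirzebruch
spectral sequences has finitely many non-zero columns, and its differentials are
torsion. Hence it degenerates, and the colimit of $MU^*(U')$ is torsion-free.
After shrinking $U$, the class of $f$ thus lies in $MU^*(U)\otimes L$. We conclude
by the second part of Lemma~\ref{lem:L}, since $L_0$ is spanned by the class of a
point.
\end{proof}

\begin{prop}\label{prop:MU}
If $p$ is odd, every model $X$ of $BG$ has a decomposition of the diagonal in
integral complex cobordism.
\end{prop}
\begin{proof}
Let $(V_i,U_i)_{i\ge1}$ be an admissible gadget for $\wh Q$ as in
\cite[\S~2.1]{Krishna}. Thus $V_i=V_1^{\oplus i}$, the group acts freely on the open
subset $U_i\supseteq U_1^i$ with smooth quasi-projective quotient, and the
codimension of $V_i\setminus U_i$ tends to infinity. The connectivity of
$U_i/\wh Q\to B\wh Q$ also tends to infinity. Hence Lemma~\ref{lem:Generic} shows
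that the diagonal map $U_1/\wh Q\to U_i/\wh Q$ is small for $i\gg0$.

The first projection is a rational retraction of this map. By
Lemma~\ref{lem:Formal}(2), the identity of a smooth compactification of
$U_1/\wh Q$ is small. Since $U_1/Q\to U_1/\wh Q$ is a $\G_m^l$-torsor,
Lemma~\ref{lem:Formal}(3) shows that the identity of every model of $BQ$ is small.

Suppose that $X$ is birational to $V/G$. The map $V/Q\to V/G$ has degree $|H|$,
which is prime to $p$. By parts (2) and (1) of Lemma~\ref{lem:Formal},
${\rm id}_X$ is small. But $H_2(X,\Z_{(p)})$ is torsion-free, by~\eqref{eqn:Br} and
Lemma~\ref{lem:Acyclic}. We conclude that the integral class $[{\rm id}_X]$ is
killed on a dense open subset by an integer prime to $p$.

Finally, $V/\Gamma$ is rational because $\Gamma$ is abelian, and the degree of
$V/\Gamma\to V/G$ is a power of $p$. The arguments of Lemma~\ref{lem:Formal}, with
$p$ inverted, show that $[{\rm id}_X]$ is also killed on a dense open subset by a
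power of $p$. This completes the proof.
\end{proof}

\section{Comparison of motivic and complex cobordism}\label{section:Main}
We can now prove our main result.

\begin{thm}\label{thm:Main}
For every prime $p$ and every integer $r\ge2$, there is a finite solvable group
$G$ such that the following hold for every model $X$ of $BG$.
\begin{enumerate}
\item $H^i(BG,\Z/p)=0$ for $0<i\le r$.
\item $A_0(X_E)$ contains an element of order $p$, where $E$ is the function field
of a smooth projective complex surface.
\item If $p$ is odd, then $X$ has a decomposition of the diagonal in complex
cobordism.
\end{enumerate}
\end{thm}
\begin{proof}
Let $G$ be the group of \S~\ref{section:Acyclic}. Then (1) is
Lemma~\ref{lem:Acyclic} and (3) is Proposition~\ref{prop:MU}. Part (2) follows
from Lemma~\ref{lem:Special} and Theorem~\ref{thm:Criterion}.
\end{proof}

\begin{cor}\label{cor:Main}
Let $G$, $X$ and $E$ be as in Theorem~\ref{thm:Main} and let $d=\dim(X)$.
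\begin{enumerate}
\item The elements of order $p$ in $A_0(X_E)$ pair trivially with
$H^i_{\rm nr}(\C(X),\Q/\Z)$ for all $i$.
\item The class $[\Delta_X]-[X\times x]$ is non-zero in
$MGL^{2d,d}(U\times X)\otimes\Z_{(p)}$ for every dense open subset $U\subseteq X$.
For odd $p$, its realization in $MU^{2d}(U\times X)$ vanishes if $U$ is small
enough.
\end{enumerate}
\end{cor}
\begin{proof}
The pairing in (1) takes values in $H^i(E,\Q/\Z)$, which vanishes for $i\ge3$. For
$i=0$, it factors through the degree. For $i=1$, the unramified group vanishes
since $X$ is unirational. For $i=2$, it is $\Br(X)$, which has order prime to $p$
by~\eqref{eqn:Br}. Part (2) follows from Theorem~\ref{thm:Main},
\S~\ref{subsection:Models} and the natural map $MGL^{2d,d}\to\CH^d$.
\end{proof}

\begin{remk}\label{remk:Limits}
In Theorem~\ref{thm:Main}(3), the class supported on $(X\setminus U)\times X$ is
not asserted to be algebraic, as it is in the cohomological decompositions
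considered in \cite{Ottem}. The theorem implies that $H^i(X,\Q/\Z)$ maps to zero in
$H^i(\C(X),\Q/\Z)$ for all $i>0$ when $p$ is odd. We do not know whether the higher
unramified cohomology groups of $X$ themselves vanish, nor whether part~(3) holds
for $p=2$.
\end{remk}

\end{document}
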